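\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\JJ}{\mathbf{J}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Sine}{\mathrm{Sine}_1}
\newcommand{\step}[2]{\par\smallskip\noindent\textsc{Step #1} (#2). }

\title{The Gaussian free field and the bead process\\
in sequentially growing random regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

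\begin{document}
\maketitle

\begin{abstract}
Let $d\ge2$ independent random permutations grow by the Chinese Restaurant
Process. They generate a sequence of random $2d$-regular graphs that gains one
vertex at a time. Keeping $d$ fixed, we determine the joint fluctuations of
the bulk eigenvalues of these graphs on every scale below the macroscopic one.
On all mesoscopic scales the eigenvalue counting function, as a function of
the energy and the number of vertices, converges to the Gaussian free field in
an explicit complex coordinate. On the scale of the eigenvalue spacing, the
spectra of consecutive graphs converge to a stationary Markov chain of $\Sine$
processes. Adding one vertex amounts to $2d$ steps of the bead process, with
explicit parameters.
\end{abstract}

\section{Introduction}

Add $d$ independent uniform $n\times n$ permutation matrices to their
transposes. The sum $A_n$ is the adjacency matrix of a $2d$-regular multigraph
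$G_n$, known as the permutation model. Johnson and Pal \cite{JP} coupled these
graphs for all $n$ by growing the permutations $\pi_1,\dots,\pi_d$ according
to the Chinese Restaurant Process (CRP). Independently in each permutation,
the element $n+1$ is placed after one of the $n$ old elements or in a cycle of
its own, the $n+1$ choices being equally likely. Typically, then, $G_{n+1}$
arises by cutting $d$ random edges of $G_n$ and joining the loose ends to a
new vertex.

This sequence was proposed as a sparse counterpart of the minors of a Wigner
matrix, whose eigenvalues have two remarkable scaling limits. Borodin
\cite{Bor} showed that their counting function converges to the Gaussian free
field (GFF). At the level of single eigenvalues, consecutive minors converge
to a Markov chain of interlacing configurations called the bead process
\cite{Bou,NV,Hua}.

For the graphs, it is proved in \cite{JP} that polynomial eigenvalue
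statistics converge to linear functionals of a system of Yule processes. This
limit is Markov but not Gaussian, and the covariance of the GFF is found only
after a second limit $d\to\infty$. Two difficulties are pointed out there. The
support of the spectrum does not widen with $n$, so that Borodin's complex
coordinate has no evident analogue at fixed degree. Also, the spectra of $G_n$
and $G_{n+1}$ need not interlace, and the relation between them involves the
eigenvectors. We show that both the GFF and the bead process are nevertheless
present for every fixed $d\ge2$.

\subsection{Main results}

Fix $d\ge2$, put $q=2d-1$, and fix an energy $E$ with $|E|<2\sqrt q$. Let
\[
\rho(x)=\frac{d\sqrt{(4q-x^2)_+}}{\pi(4d^2-x^2)},\qquad
s=\sqrt{4q-E^2},\qquad \zeta_0=\frac{E-is}{2q}.
\]
Here $\rho$ is the Kesten--McKay density. With the normalization of
\cite{Bor}, the centered \emph{height function} is
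\[
\mathcal H(x,n)=\sqrt{\frac\pi2}\,\Bigl(\#\{\text{eigenvalues of $A_n$ in }
[x,\infty)\}-n\int_x^\infty\rho\Bigr).
\]

\begin{thm}\label{thm:gff}
Let $M=M_n$ satisfy $M\to\infty$ and $M/n\to0$, and put
$\xi(x,t)=(1-\zeta_0)t-ix/s$. For every real $f\in C_c^\infty(\RR^2)$ with
$\int f=0$, the random variable
\[
\iint f(x,t)\,\mathcal H\Bigl(E+\frac{xM}{n},\,n+\lfloor tM\rfloor\Bigr)\,dx\,dt
\]
converges in law to a centered Gaussian variable with variance
\[
-\frac1{2\pi}\int_{\RR^2}\int_{\RR^2}f(p)f(p')\log|\xi(p)-\xi(p')|\,dp\,dp'.
\]
\end{thm}

By linearity the convergence holds jointly for finitely many $f$. Thus the
height function converges to the whole-plane GFF, modulo an additive constant,
in the coordinate $\xi$.

\begin{rmk}
Up to a constant factor, $\xi$ is the linearization of
\begin{equation}\label{eq:Omega}
\Omega(x,n)=n\Bigl(\frac{x+i\sqrt{4q-x^2}}2-1\Bigr),
\end{equation}
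which maps $(-2\sqrt q,2\sqrt q)\times(0,\infty)$ bijectively onto the upper
half plane $\HH$. This is the analogue of Borodin's coordinate. The spectrum
of each graph is sent to a semicircle, but these semicircles are not
concentric.
\end{rmk}

Next we look at single eigenvalues. Let $\Sine$ be the bulk limit of the
Gaussian orthogonal ensemble (GOE), normalized to have intensity one. Given a
configuration $\{y_l\}\subset\RR$ and $\theta\in\RR$, take independent standard
Gaussian variables $g_l$ and form the set of solutions $y$ of
\begin{equation}\label{eq:bead}
\lim_{L\to\infty}\sum_{|y_l|\le L}\frac{g_l^2}{y_l-y}=\pi\theta.
\end{equation}
Call the resulting transition kernel $\Kk_\theta$. It is the kernel of the
$\beta=1$ bead process of Najnudel and Vir\'ag \cite{NV}. They show that it is
defined for almost every realization of $\Sine$, puts one new point in each
gap, and preserves the law of $\Sine$.

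\begin{thm}\label{thm:bead}
Let $\Xi^{(n)}_j$ be the point process $\{n\rho(E)(\lambda-E)\}$, where
$\lambda$ runs over the eigenvalues of $A_{n+j}$. As $n\to\infty$, the
sequence $(\Xi_j^{(n)},\,j\ge0)$ converges in law, in the product of the vague
topologies, to the stationary Markov chain with marginal $\Sine$ and
transition kernel
\[
\bigl(\Kk_{-(2q+E)/s}\bigr)^{d}\,\bigl(\Kk_{(2q-E)/s}\bigr)^{d-1}\,
\Kk_{-(2+E)/s}.
\]
\end{thm}

So the Markov property discovered in \cite{JP} for global statistics holds for
the eigenvalues themselves. The eigenvectors enter the limit only through the
fresh weights $g_l^2$.

\begin{rmk}
Put $E=e\sqrt q$ and let $d$ grow. The first two parameters tend to
$\mp\infty$, and the last tends to $-e/\sqrt{4-e^2}$, which is the parameter
for GOE minors at energy $e$. Our theorems concern fixed $d$ and the bulk. We
make no claim about the spectral edges.
\end{rmk}

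\subsection{Existing literature}

Global fluctuations in the permutation model were found in \cite{DJPP}. The
connection with the GFF made in \cite{JP} was developed by Johnson \cite{Joh}
and by Ganguly and Pal \cite{GP}. These works use macroscopic statistics and
send $d$ to infinity.

Much more is known about a single uniformly random regular graph of fixed
degree. Local laws were proved in \cite{BHY,HY} and edge universality in
\cite{HMY}. Convergence to $\Sine$ in the bulk was recently proved in
\cite{OAI} and by He, Huang and Wang \cite{HHW}, the latter using the
characterization of $\Sine$ by loop equations \cite{BH}. Lee \cite{Lee} proved
a mesoscopic central limit theorem. These are the results closest to ours.
They correspond, in a different model, to a single time in
Theorems~\ref{thm:gff} and~\ref{thm:bead}. We do not use them.

Our method is to cut all the edges of $G_n$ and restore them in random order,
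following the scattering matrix of the loose ends. The growth of the graph
then becomes a perturbation of the initial condition, on the same footing as a
change of energy. Several ingredients come from earlier work. Attaching
infinite trees to loose ends is the tree extension of \cite{BHY}. The Appendix
adapts the entropy and heat flow argument of Backhausz and Szegedy \cite{BS}
to labeled edges, with the Gaussian noise used in \cite{HHW}. Combining
rotations of Gaussian eigenvector entries with a rewiring of edges, as we do
in Proposition~\ref{prop:coe}, is also a central idea of \cite{HHW}. The
approximation of the bead process by circular ensembles is from \cite{NV}.

\section{Preliminaries}

We write $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$ for the operator,
Hilbert--Schmidt and trace norms. The constants $c,C>0$, and those implicit in
$\lesssim$ and $O(\cdot)$, depend only on $d$, $E$ and other fixed parameters.
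We take $n$ large. The symbol $o_k(1)$ denotes a quantity that tends to zero,
in probability if it is random, when first $n\to\infty$ and then $k\to\infty$.

For $z\in\HH$ let $\zeta=\zeta(z)$ be the root of $q\zeta^2-z\zeta+1=0$ with
$q|\zeta|^2<1$. Then $\Im\zeta<0$, and $\zeta$ continues analytically through
$E$ with $\zeta(E)=\zeta_0$. On the $2d$-regular tree, the resolvent
$(z-A)^{-1}$ has entry $\zeta^{r+1}/(1-\zeta^2)$ at distance $r$. Integrating
the diagonal entry gives
\begin{equation}\label{eq:logpot}
\int\log(z-x)\rho(x)\,dx=-\log\zeta-(d-1)\log(1-\zeta^2).
\end{equation}
We put $\kappa(z)=(1-|\zeta|^2)/(2|\Im\zeta|)$, so that $\kappa(E)=(q-1)/s$.

\subsection{The Chinese Restaurant Process and open graphs}

Fix a sequence of integers $L_n=o(n)$. A \emph{point} is a pair $a=(z,n')$
with $\Im z\ge0$. It has \emph{size at most $L$} if $n|z-E|\le L$ and
$0\le n'-n\le L$. Always $1\le L\le L_n$, and our estimates are uniform over
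points of size at most $L_n$.

Call the vertices $1,\dots,n$ old and the others new. In each permutation on
$[n+L_n]$, record the string of new vertices that follows each old vertex, as
well as the cycles with no old vertex. A permutation of $[n+L_n]$ is
equivalent to these \emph{insertion data} together with the induced
permutation of $[n]$. Hence the insertion data are independent of $G_n$.

We call the edges of $G_n$ \emph{links}. The link $x\to\pi_i(x)$ has color $i$
and consists of the half-edges $(\pi_i,x)$ and $(\pi_i^{-1},\pi_i(x))$. There
are $2d$ \emph{labels} $\ell=\pi_i^{\pm1}$, and $\bar\ell$ is the inverse of
$\ell$. Each link is also an edge of $G_{n'}$, if we move the half-edge
$(\pi_i,x)$ to the last vertex of $[n']$ in the string following $x$, when
there is one. Cutting all links in $G_{n'}$ leaves an \emph{open graph}
$O_{n'}$, which depends only on the insertion data. Let $T=T_{n'}$ be the
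matrix sending each of the $2dn$ half-edges to its vertex, and let $\sigma$
exchange the two halves of every link. Then
\[
A_{n'}=A(O_{n'})+T\sigma T^T .
\]

Every edge of $O_{n'}$ has a new endpoint, so at least half the vertices of a
cycle are new. The expected number of cycles in $O_{n+L_n}$ is therefore at
most $\sum_{l\ge1}(4d)^l(L_n/n)^{l/2}=o(1)$. The same bound holds for each
fixed $n'$, but we need all $n'$ at once. For this, join each new vertex to
the $d$ vertices after which it was inserted, using a loop if it started a new
cycle. The same count shows that this auxiliary graph is a forest with
probability $1-o(1)$. In that case every new vertex is inserted into $d$
different components of the current open graph, and by induction every
$O_{n'}$ is a forest. Until the end of Section~\ref{sec:gff} we condition on
insertion data with this property.

\subsection{Scattering matrices}

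List the links of each color in a uniformly random order $j=0,\dots,n-1$. Let
$e_{\ell,j}$ be the half-edge with label $\ell$ in the $j$th link, viewed as a
basis vector. The $2d$ orderings obtained in this way are independent and
uniform. We use the Helmert basis
\[
\alpha_{\ell,m}=\frac{m\,e_{\ell,m}-\sum_{j<m}e_{\ell,j}}{\sqrt{m(m+1)}}
\quad(1\le m<n),\qquad
\alpha_{\ell,n}=\frac1{\sqrt n}\sum_je_{\ell,j}.
\]
It is orthonormal and $\sigma\alpha_{\ell,m}=\alpha_{\bar\ell,m}$. We also
write $\sigma$ for the $2d\times2d$ matrix of $\ell\mapsto\bar\ell$, and $\JJ$
for the $2d\times2d$ matrix of ones.

Let $\Pi_m$ project onto the span of the $\alpha_{\ell,j}$ with $j\le m$, and
let $\Pi^\ell$ project onto the half-edges with label $\ell$. Let $\Ff_m$ be
generated by the $e_{\ell,j}$ with $j>m$, and write $\E_m=\E[\,\cdot\mid\Ff_m]$.
The remaining half-edges are \emph{open} at level $m$. Time will run from
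$m=n$ down to $m=0$. The reason for using this basis is that, given $\Ff_m$
with $m<n$, the vectors $\alpha_\ell=\alpha_{\ell,m}$ are independent and
\begin{equation}\label{eq:iso}
\alpha_\ell=\sqrt{1+1/m}\;\Pi_me_{\ell,m},\qquad
\E_m\alpha_\ell=0,\qquad \E_m\alpha_\ell\alpha_\ell^T=\Pi^\ell\Pi_m/m.
\end{equation}

For a point $a$ define the $\Ff_m$-measurable matrices
\[
H_m=z-A_{n'}+T(\sigma-\zeta)\Pi_mT^T,\qquad
\Gamma_m=\Gamma_m^a=\Pi_m\bigl((1-\zeta^2)T^TH_m^{-1}T-\zeta\bigr)\Pi_m .
\]
We regard the \emph{scattering matrix} $\Gamma_m$ as acting on the range of
$\Pi_m$. It is complex symmetric. At one end, $H_0=z-A_{n'}$. At the other,
$H_n$ describes the forest $O_{n'}$ with an infinite branch attached to every
half-edge. So $\Gamma_n$ has zero diagonal, and its entry at two distinct
half-edges whose vertices are at distance $r$ is $\zeta^{r+1}$.

For two points $a,b$ and a real number $\kappa$, define the \emph{defect}
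\[
D_m^{ab}=1+\kappa^2-(\Gamma_m^b+i\kappa)^*(\Gamma_m^a+i\kappa).
\]

\begin{lemma}\label{lem:algebra}
Suppose the points have $\Im z>0$.
\begin{enumerate}
\item[(i)] With $\kappa=\kappa(z)$ we have $D_m^{aa}\ge0$. In particular
$\|\Gamma_m\|\lesssim1$.
\item[(ii)] Let $k<l$, and let $B$ be the compression of $\Gamma_l$ to the
range of $\Pi_l-\Pi_k$. Put $Q=(\sigma-B)^{-1}$ on that space and $Q=0$ on its
complement, and put $R=(1+Q\Gamma_l)\Pi_k$. Then
\begin{gather*}
\Gamma_k=\Pi_k(\Gamma_l+\Gamma_lQ\Gamma_l)\Pi_k,\qquad
\det H_k=(1-\zeta^2)^{-d(l-k)}\det(1-\sigma B)\det H_l,\\
D_k^{ab}=R_b^*D_l^{ab}R_a,\qquad
\partial_z\Gamma_k=R^T(\partial_z\Gamma_l)R .
\end{gather*}
The compression of $T^TH_k^{-1}T$ to the same space is
\begin{equation}\label{eq:green}
G_{\rm tree}+\frac{(1+\zeta\sigma)B(1-\sigma B)^{-1}(1+\zeta\sigma)}{1-\zeta^2},
\qquad G_{\rm tree}=\frac{\zeta(1+\zeta\sigma)}{1-\zeta^2}.
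\end{equation}
\item[(iii)] Let $B_m$ be the $2d\times2d$ matrix $B$ for $(k,l)=(m-1,m)$.
Let $Y_m$ be the argument of $\det(1-t\sigma B_m)$ at $t=1$, continued from
$t=0$. Then $|Y_m|\le2d\pi$ and
\[
Y(a):=\Im\Bigl(\tr\log(z-A_{n'})-n'\int\log(z-x)\rho(x)\,dx\Bigr)
=\sum_{m=1}^nY_m .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Im H_m=\Im z+|\Im\zeta|\,T\Pi_mT^T$. So $H_m$ is invertible, and the
compression $G$ of $T^TH_m^{-1}T$ satisfies $-\Im G\ge|\Im\zeta|\,G^*G$. This
says that $1+(\zeta-\bar\zeta)G$ is a contraction. Multiplying it by
$(1-\zeta^2)/(\zeta-\bar\zeta)$, which has modulus $\sqrt{1+\kappa^2}$, gives
$\Gamma_m+i\kappa$. This proves (i).

The formulas for $\Gamma_k$ and $\det H_k$, and \eqref{eq:green}, follow from
the Woodbury identity, since $(\zeta-\sigma)^{-1}=-(\zeta+\sigma)/(1-\zeta^2)$.
Differentiating the first gives $\partial_z\Gamma_k$. If $x=R_ax_0$ and
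$y=\Gamma_l^ax$, then $\Pi_ky=\Gamma_k^ax_0$, while $y=\sigma x$ on the range
of $\Pi_l-\Pi_k$. Define $x',y'$ in the same way for $b$. That range
contributes nothing to
\[
\langle x',D_l^{ab}x\rangle=\langle x',x\rangle-\langle y',y\rangle
+i\kappa(\langle x',y\rangle-\langle y',x\rangle),
\]
which proves the formula for $D_k^{ab}$.

The inequality in (i) passes to $B_m$. If $B_mx=\sigma x/t$ with $x\ne0$ and
$t>0$, it gives $t\ge1$. Also $t=1$ is excluded because $H_{m-1}$ is
invertible. So the polynomial $\det(1-t\sigma B_m)$, of degree at most $2d$,
has no zero in $[0,1]$, and $Y_m$ is bounded and continuous in $z$. For a
forest, $\det H_n=\zeta^{-n'}(1-\zeta^2)^{n'-d(n'-n)}$. Together with (ii) and
\eqref{eq:logpot} this proves (iii) modulo $2\pi$. Both sides tend to zero as
$z\to i\infty$.
\end{proof}

Being a bounded rational function of $\zeta$, the matrix $\Gamma_m$ extends
continuously to real $z$. There $(\Gamma_m+i\kappa(z))/\sqrt{1+\kappa(z)^2}$
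is unitary, by the proof of (i), and (ii) remains true when $\sigma-B$ is
invertible. In all cases $\Gamma_{m-1}-\Gamma_m$ has bounded norm and rank, so
\begin{equation}\label{eq:jump}
\|\Gamma_{m-1}-\Gamma_m\|_1\lesssim1 .
\end{equation}

\section{The process of scattering matrices}

\subsection{Heuristics for the complex coordinate}

This subsection explains \eqref{eq:Omega} and is not used in the proofs. By
Ihara's formula, the height function is essentially the imaginary part of
$\sum_k\zeta^kN_k$, where $N_k$ counts $k$-cycles. In the limit process of
\cite{JP}, $N_k$ is Poisson with mean about $q^k/2k$, and each cycle grows as
a Yule process. When the number of vertices is multiplied by $1/p$, the
conditional mean of $\zeta^{\rm length}$ for a $k$-cycle becomes
$(p\zeta/(1-(1-p)\zeta))^k$. This M\"obius map is a dilation in the variable
$1/\zeta-1$. Summing over $k$ gives a covariance proportional to
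$-\log|(\Omega-\Omega')/(\Omega-\bar\Omega')|$, with $\Omega=n(1/\zeta-1)$.

At scale $M$, however, the relevant cycles have length about $n/M$, which may
be far beyond the range of the Poisson approximation. We use the sum in
Lemma~\ref{lem:algebra}(iii) instead. It is close to a martingale, and the
fluctuations at scale $M$ come from the levels $m$ comparable to $M$.

\subsection{One step of the process}

Fix $m<n$ and drop it from the notation. By \eqref{eq:iso}, for
$\Ff_m$-measurable $K$ and $\ell\ne\ell'$,
\begin{equation}\label{eq:moments}
\E_m|K\alpha_\ell|^2\le\frac{\|K\|_2^2}m,\qquad
\E_m|\alpha_\ell^TK\alpha_\ell|\le\frac{\|K\|_1}m,\qquad
\E_m|\alpha_\ell^TK\alpha_{\ell'}|^2\le\frac{\|K\|_2^2}{m^2}.
\end{equation}
If we also condition on $\alpha_\ell$, the last mean is at most $\|K\|^2/m$.

Write $\delta_\ell=B_{\ell\ell}$ and $\gamma_i=B_{\pi_i,\pi_i^{-1}}$, and set
\[
\mu_\ell=\E_m\delta_\ell=\frac1m\tr\Pi^\ell\Gamma,\qquad
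V=\frac1m\sum_e|\Gamma_{ee}|^2 .
\]
We consider a bounded number of points at a time. Among all their matrices
$B$, let $\delta$ be the largest modulus of a diagonal entry and $\tau$ that
of an off-diagonal entry. Let $u$ be the largest modulus of a product of two
entries at different unordered positions $\{\ell,\ell'\}$. In this subsection
we assume that $V\lesssim m^{-0.6}$ for each point. Then
\begin{equation}\label{eq:small}
\E_m\tau^2\lesssim m^{-1},\qquad\E_m\delta^2\lesssim m^{-0.6},\qquad
\E_mu^2\lesssim m^{-1.2}.
\end{equation}
Expanding the determinant gives
\begin{equation}\label{eq:det}
\det(1-\sigma B)=\prod_i(1-\gamma_i)^2
-\frac12\sum_{\ell'\ne\bar\ell}B_{\ell\ell'}B_{\bar\ell\bar\ell'}
+O(u\tau+u^2).
\end{equation}
Indeed, a monomial of degree at least three involves two different positions,
and one with only diagonal entries is a product of terms
$\delta_\ell\delta_{\bar\ell}$.

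Call the step \emph{regular} if $\tau\le2/3$ and $u\le c_1$. The constant
$c_1$ is so small that \eqref{eq:det} is then bounded away from zero. The
indicator of an irregular step is $O(\tau^2+u^2)$, so its conditional
probability is $O(1/m)$. On a regular step $Q$ is bounded. Its expansion
begins with $\sigma+\sigma B\sigma$, and for diagonal $B$ it consists of
explicit $2\times2$ blocks. Cramer's rule therefore gives
\begin{equation}\label{eq:Q}
Q_{\ell\ell}=\delta_{\bar\ell}
+O\bigl(\tau^2+\tau\delta+|\delta_\ell||\delta_{\bar\ell}|^2\bigr),\qquad
Q_{\ell\ell'}=\sigma_{\ell\ell'}+O(\tau+u)\quad(\ell\neq\ell').
\end{equation}

Since $(1+Q\Gamma)(\Pi_m-\Pi_{m-1})=Q\sigma$, we have
\begin{equation}\label{eq:RR}
R_aR_b^*-1=Z-Q_a(D^{ab})^TQ_b^*,\qquad
Z=Q_a\Gamma^a+\Gamma^{b*}Q_b^*+i\kappa Q_a(\Gamma^a-\Gamma^{b*})Q_b^* .
\end{equation}

\begin{lemma}\label{lem:step}
Replace $Q$ by zero on irregular steps. For $\Ff_m$-measurable $K,K'$ on the
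range of $\Pi_m$:
\begin{enumerate}
\item[(i)] $\E_m\tr QK=m^{-1}\sum_\ell\mu_{\bar\ell}\tr\Pi^\ell K
+O\bigl(\min(m^{-1.5}\|K\|_1,\,m^{-0.8}\|K\|)\bigr)$;
\item[(ii)] $|\E_m\tr KZ|\lesssim m^{-1.3}\|K\|_1$ and
$\E_m\|KZK'\|_1^2\lesssim m^{-1.6}\|K\|_2^2\|K'\|_2^2$;
\item[(iii)] $\E_m|\tr KQ_a(D^{ab})^TQ_b^*|\lesssim
(m^{-1.3}+m^{-2}\|D^{ab}\|_1)\|K\|_1$.
\end{enumerate}
If $\|D^{ab}\|_2\lesssim1$, then \textup{(ii)} holds for the whole right side
of the first equation in \eqref{eq:RR}.
\end{lemma}

\begin{proof}
The convention adds $O(u^2)$ to the first error in \eqref{eq:Q}. The main
terms of \eqref{eq:Q} give the sum in (i), by \eqref{eq:iso}. The diagonal
error has mean $O(m^{-0.8})$, and mean $O(m^{-0.5})$ given $\alpha_\ell$. The
off-diagonal error has $L^2$ norm $O(m^{-0.5})$. Now \eqref{eq:moments} proves
(i).

Let $N$ be a matrix of bounded norm with $\sum_e|N_{ee}|^2\lesssim m^{0.4}$.
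In both $Q$ and $Q_aNQ_b^*$, the coefficient of $\alpha_\ell\alpha_\ell^T$ is
bounded by a multiple of the largest entry, at a position other than
$(\ell,\ell)$, of the $2d\times2d$ compressions involved. Its mean square
given $\alpha_\ell$ is thus $O(m^{-0.6})$. The off-diagonal coefficients of
$Q_aNQ_b^*$ also have mean square $O(m^{-0.6})$. With \eqref{eq:moments}, (i)
and $|\mu|\lesssim\sqrt V$, this proves the first bound in (ii). For the
second, expand $KZK'$ into matrices of rank one. Those with two different
labels contribute $O(m^{-2})\|K\|_2^2\|K'\|_2^2$ by independence, and the
others contribute $O(m^{-0.6}m^{-1})\|K\|_2^2\|K'\|_2^2$. Taking
$N=(D^{ab})^T$ gives the last assertion.

For (iii), argue in the same way. The only new terms are the diagonal entries
$\alpha_{\ell'}^TD^{ab}\alpha_{\ell'}$ with $\ell'\ne\ell$ in the coefficient
of $\alpha_\ell\alpha_\ell^T$. Their absolute mean is at most $\|D^{ab}\|_1/m$.
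\end{proof}

\subsection{Stability of the process}

Let $\Phi_{ef}$ be one of $\Gamma^a_{ef}\overline{\Gamma^b_{ef}}$,
$\Gamma_{ef}^a\Gamma_{ef}^b$ or $|\Gamma_{ef}^a|^{2p}$, with a fixed integer
$p\ge2$. The corresponding \emph{overlap} is the $2d\times2d$ matrix whose
$(\ell,\ell')$ entry is $m^{-1}\sum\Phi_{ef}$, the sum being over $e$ with
label $\ell$ and $f$ with label $\ell'$. We denote the three overlaps by
$h_m^{ab}$, $k_m^{ab}$ and $I_m^{(p)}$. They have bounded norm.

\begin{prop}\label{prop:stable}
For a bounded number of points and overlaps there is a random level $m_*$,
with $\P[m_*>j]\lesssim e^{-j^c}$, such that the following holds for
$m_*\le m<n$.
\begin{enumerate}
\item[(i)] $V_m\le m^{-0.6}$ and $|\mu_m|\le m^{-0.6}$.
\item[(ii)] Each overlap is within $m^{-0.4}$ of a sequence satisfying
\[
h_{m-1}=h_m+m^{-1}\bigl(-h_m+h_m\sigma h_m+O(m^{-0.3})\bigr).
\]
\item[(iii)] $\|k_m^{ab}\|+\|I_m^{(2)}\|\lesssim(m/n)^{1/2}+m^{-0.3}$.
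\end{enumerate}
The expected number of irregular steps is $O(1)$, and the expected number with
$k<m<n$ is $o_k(1)$.
\end{prop}

\begin{proof}
In the first two steps we assume (i) at level $m$. Each of the sums $m\mu$,
$mV$ and $mh$, where $h$ is an overlap, is Lipschitz in $\Gamma$ for the trace
norm, because its gradient has bounded operator norm. (For $I^{(p)}$ use the
Schur test.) By \eqref{eq:jump} their increments are bounded. Irregular steps
thus contribute $O(1/m)$ to the conditional means and variances of these
increments.

Put $r_e=\sum_\ell|(\Gamma\alpha_\ell)_e|$, so that $\sum_er_e^2\lesssim1$ and
$\E_mr_e^2\lesssim1/m$. On a regular step, for $e,f$ that stay open,
\begin{equation}\label{eq:entries}
(\Gamma_{m-1})_{ef}=\Gamma_{ef}+(\Gamma Q\Gamma)_{ef}
+O\bigl((r_e+r_f)/m+m^{-2}\bigr).
\end{equation}
The error comes from the averages subtracted by $\Pi_{m-1}$. It is a matrix of
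bounded rank and of norm $O(m^{-1/2})$. At the half-edge $e_{\ell,m}$ that is
being closed, the row of $\Gamma Q\Gamma$ has norm $O(\delta+\tau)$. Its
diagonal entry there is $O(\tau^2+\tau\delta+|\delta_\ell|^2|\delta_{\bar\ell}|)$,
which has mean $O(m^{-0.8})$.

\step{1}{Overlaps}
We compute the mean increment of $mh$ up to $O(m^{-0.3})$. Deleting the closed
rows and columns contributes $-2h$. By the preceding remarks, what remains is
the effect of adding $y=\Gamma Q\Gamma$ to the whole of $\Gamma$. Entrywise,
\[
\Phi(\Gamma+y)=\Phi(\Gamma)+\nabla\Phi(\Gamma)\cdot y+\Phi(y)+O(|\Gamma||y|^2).
\]
The linear terms add up to expressions $\tr QK$ with $\|K\|\lesssim1$, and
their conjugates. They are negligible by Lemma~\ref{lem:step}(i). The last
terms have total mean
$\lesssim m^{-2}\sum_{e,f}|\Gamma_{ef}|+m^{-0.6}\lesssim m^{-0.5}$.

In $\Phi(y)$ we may replace $Q$ by $\sigma$, at a total cost
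$O(\delta+\tau)$. Then
$y_{ef}=\sum_\ell(\Gamma\alpha_\ell)_e(\Gamma\alpha_{\bar\ell})_f$. For
quadratic $\Phi$, the cross terms between $\ell\ne\ell'$ contain a factor
$\alpha_\ell^TK\alpha_{\ell'}$ with $\|K\|\lesssim1$. For the others, they are
bounded by multiples of
$\sum_e|(\Gamma\alpha_\ell)_e|^2|(\Gamma\alpha_{\ell'})_e|$. Either way their
mean is $O(m^{-0.5})$. Since $\Phi$ is multiplicative, the remaining terms
have mean $h\sigma h+O(1/m)$. Accounting for the change from $1/m$ to
$1/(m-1)$,
\[
\E_m[h_{m-1}-h_m]=m^{-1}\bigl(-h_m+h_m\sigma h_m+O(m^{-0.3})\bigr).
\]

\step{2}{The diagonal}
The increment of $m\mu_\ell$ is
$\tr(Q\Gamma\Pi^\ell\Gamma)-\delta_\ell-(BQB)_{\ell\ell}$. Its mean square is
$O(m^{-0.6})$, and Lemma~\ref{lem:step}(i) gives
\[
\E_m[\mu_{m-1}-\mu_m]=m^{-1}\bigl(k^{aa}_m\sigma\mu_m+O(m^{-0.8})\bigr).
\]
For $V$, the deletion of the closed half-edges cancels the change of
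normalization in the mean, up to $O(m^{-2})$. By \eqref{eq:entries}, the rest
of the increment of $mV$ is
\[
2\Re\tr\bigl(Q\,\Gamma\operatorname{diag}(\overline{\Gamma_{ee}})\Gamma\bigr)
+\sum_e|(\Gamma Q\Gamma)_{ee}|^2,
\]
up to terms with mean $O(m^{-0.8})$. The first term has mean $O(m^{-0.8})$ by
Lemma~\ref{lem:step}(i), since $\sum_e|\Gamma_{ee}|\lesssim m^{0.7}$. Its
square is $O(\sum_e|\Gamma_{ee}|^2r_e^2)$, which has mean $O(V)$. The second
term is bounded, and by \eqref{eq:Q} its mean is $O(V\|I^{(2)}\|+1/m)$. So the
increment of $mV$ has mean square $O(m^{-0.6})$, and
\[
\E_m[V_{m-1}-V_m]\le Cm^{-1}\bigl(\|I_m^{(2)}\|V_m+m^{-0.8}\bigr).
\]

\step{3}{Integration}
Stop at the first level where (i) fails, and consider the martingale parts
accumulated from level $n-1$ to level $m$. Their jumps are $O(1/m)$. The total
conditional variance is $O(m^{-1.6})$ for $\mu$ and $V$, and $O(1/m)$ for the
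overlaps. By Freedman's inequality they are at most $m^{-0.75}$ and $m^{-0.4}$
respectively, except with probability $O(e^{-m^c})$. Let $m_*$ exceed a large
constant and every level at which one of these bounds fails. The rest of the
argument is deterministic. Statement (ii) holds down to $m_*$ or the stopping
level, whichever comes first.

The limiting equation in (ii) is solved by
\begin{equation}\label{eq:riccati}
h_{tm}=t\,h_m\bigl(1-(1-t)\sigma h_m\bigr)^{-1},\qquad0<t\le1 .
\end{equation}
By Gronwall's inequality, this holds up to $o(1)$ as $m\to\infty$ on any range
$t\ge\eps$ on which the inverse is bounded. All but $o(n)$ vertices of
$O_{n'}$ are isolated. So, by \eqref{eq:jump}, at level $n-1$ we have
$V,|\mu|\lesssim1/n$ and
\[
h^{ab}=q^{-1}(\JJ-1)+o(1),\quad k^{ab}=\zeta_0^2(\JJ-1)+o(1),\quad
I^{(p)}=q^{-p}(\JJ-1)+o(1).
\]
The eigenvalues of $\sigma(\JJ-1)$ are $q$ and $\pm1$. Also $q\zeta_0^2$ is a
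point of the unit circle other than $1$. For $k^{ab}$ and $I^{(p)}$, the
inverse in \eqref{eq:riccati} is therefore bounded on all of $[0,1]$. Hence
$k^{ab}$ and $I^{(2)}$ have norm below $1/4$ at some level $\eps_0n$. From
there on, (ii) contracts their norms by a factor $1-1/(2m)$ per step, up to
$O(m^{-1.3})$. This proves (iii).

In particular $\sum_m(\|k_m^{aa}\|+\|I_m^{(2)}\|)/m\lesssim1$. Step 2 and
Gronwall's inequality now give $V_m,|\mu_m|\lesssim m^{-0.75}$, so we never
stop above $m_*$.

\step{4}{Irregular steps}
The probabilities of $u>c_1$ are summable by \eqref{eq:small}. Moreover
\[
\P[\tau>2/3\mid\Ff_m]\le C_d\,(3/2)^{2p}(1+1/m)^{2p}\,\|I_m^{(p)}\|/m .
\]
With $p=2$, the levels $k<m\le\eps n$ contribute $O(\eps^{1/2}+k^{-0.3})$.
With general $p$, \eqref{eq:riccati} and $q\ge3$ show that the levels
$m>\eps n$ contribute at most $C(3/4)^p+o(1)$, with $C$ independent of $p$.
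Let $p\to\infty$ and $\eps\to0$.
\end{proof}

The next lemma is a weak local law. It controls the last few levels.

\begin{lemma}\label{lem:local}
For fixed $K$, if $n\Im z\to\infty$ then $\Gamma_K\to0$ in probability.
\end{lemma}

\begin{proof}
Take $k$ large and $l=k+K+1$. Build $K$ Helmert vectors for each label from
the links $k+1,\dots,l$, and let $U$ be the matrix with these columns. They
lie in the range of $\Pi_l-\Pi_k$. The compression of $\Gamma_l$ to that range
is $o_k(1)$, because these links are a uniform sample of the open half-edges,
$V_l\le l^{-0.6}$, and the rows of $\Gamma_l$ have bounded norm. By
\eqref{eq:green}, $U^TT^TH_k^{-1}TU=G_{\rm tree}+o_k(1)$.

Now condition on the graph and on the links $0,\dots,k$. The links
$k+1,\dots,l$ are a uniform sample of the others, and
$\|H_0^{-1}-H_k^{-1}\|_1\lesssim k/\Im z$. Replacing $H_k$ by $H_0$ thus costs
$O(k/(n\Im z))$ in mean. By exchangeability of the links, $U^TT^TH_0^{-1}TU$
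has the law of \eqref{eq:green} with $B=\Gamma_K$. So
$\Gamma_K(1-\sigma\Gamma_K)^{-1}\to0$ in probability, and the lemma follows.
\end{proof}

\subsection{Comparing two points}

The overlap $h^{ab}$ starts near the unstable fixed point of
\eqref{eq:riccati}, and the errors in Proposition~\ref{prop:stable}(ii) are
too large to tell when it leaves. The defect carries this information. Put
$\Delta^{ab}=\tr D_n^{ab}/(2d)$.

If $a,b$ have size at most $L$ and $\kappa=\kappa(E)$, then
$\|D_n^{ab}\|_1\lesssim L$. Indeed, each isolated vertex contributes $O(L/n)$,
and $O(L)$ half-edges belong to other components.

If $a=b$ and $\kappa=\kappa(z)$, then $\|D_n^{aa}\|_1=2d\Delta^{aa}$ is
comparable to $n\Im z$. To see this, enter the forest through $e$ and perform
a nonbacktracking random walk until exit. If it visits $N_e$ vertices, then
$(D_n^{aa})_{ee}=1-\E(q|\zeta|^2)^{N_e}$. Here $N_e\ge1$, and
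$\sum_e\E N_e=2dn'$ because the walk is doubly stochastic. Finally,
$1-q|\zeta|^2$ is comparable to $\Im z$.

\begin{prop}\label{prop:two}
\begin{enumerate}
\item[(i)] If $a,b$ have size at most $L$, then
$\E\|\Gamma_m^a-\Gamma_m^b\|_2^2\lesssim L$.
\item[(ii)] Let $M\to\infty$, let $a,b$ have size $O(M)$, and suppose that
$\Delta^{ab}/M\to\Delta$ with $\Re\Delta\ge0$. If $m/M\to v\in(0,\infty)$,
then $\tr\sigma h_m^{ab}\to v/(v+\Delta)$ in probability.
\item[(iii)] For $m\le n\Im z$, we have
$\E\|h_m^{aa}\|\lesssim(m/(n\Im z))^c+m^{-c}$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $D=D^{ab}$ and suppose that $\|D_n\|_1\lesssim L$. On a regular step,
polar decomposition gives
\[
\|D_{m-1}\|_1\le\tfrac12\tr\bigl(|D_m|R_aR_a^*\bigr)
+\tfrac12\tr\bigl(|D_m^*|R_bR_b^*\bigr).
\]
Apply \eqref{eq:RR} to the pairs $(a,a)$ and $(b,b)$, each with its own
$\kappa(z)$. The defect terms are nonpositive by Lemma~\ref{lem:algebra}(i).
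By Lemma~\ref{lem:step}(ii), the increment of $\|D_m\|_1$ is therefore bounded
above by a variable with conditional mean $O(m^{-1.3}\|D_m\|_1)$ and mean
square $O(m^{-1.6}\|D_m\|_1^2)$. Irregular steps, and levels where
Proposition~\ref{prop:stable}(i) fails, cost $O(1)$ each, and their expected
number is bounded. Hence $\E\|D_m\|_1\lesssim L$. This gives (i), because
$\|\Gamma^a-\Gamma^b\|_2^2=\tr(D^{ab}+D^{ba}-D^{aa}-D^{bb})$.

Let $A$ be large and $m_1=\lceil AL\rceil$. The following statements hold with
probability $1-O_A(L^{-c})$, with implicit constants independent of $A$.
First, by Doob's inequality, $\|D_m\|_1\lesssim L$ for all $m\ge m_1$. Second,
the increment of $\tr D_m$ is $\tr D_m(R_aR_b^*-1)$. In \eqref{eq:RR} the
terms with $Z$ add up to $O(L^{0.9})$, by Lemma~\ref{lem:step}(ii). The other
terms are bounded, and by Lemma~\ref{lem:step}(iii) their conditional absolute
means add up to $O(L/A+L^{0.7})$. By Chebyshev's inequality,
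$\tr D_{m_1}=2d\Delta^{ab}+O(L/A+L^{0.9})$.

The matrix $h=h^{ab}_m$ is symmetric, and its $\ell$th row sum is
$1-m^{-1}\tr\Pi^\ell D_m+O(m^{-0.6})$. Decompose $\CC^{2d}$ into the constants
and their complement. Both are invariant under $\sigma$. For $m\ge m_1$ the
off-diagonal blocks of $h$ are $O(L/m+m^{-0.6})$. The lower right block $h'$
starts with norm $1/q+o(1)\le1/3+o(1)$. By Proposition~\ref{prop:stable}(ii)
its drift is $m^{-1}(-h'+h'\sigma h'+O(L^2/m^2+m^{-0.3}))$, so its norm stays
below $1/2$. We conclude that, for large $L$,
\begin{equation}\label{eq:block}
h_{m_1}=\begin{pmatrix}1-\Delta^{ab}/m_1+O(A^{-2})&O(A^{-1})\\
O(A^{-1})&h'\end{pmatrix},\qquad\|h'\|\le\frac12 .
\end{equation}

For (ii), take $L=M$ and use \eqref{eq:riccati} from level $m_1$, for
$v/A\le t\le1$. The Schur complement of the lower right block of
$1-(1-t)\sigma h_{m_1}$ is $t+(1-t)\Delta/A+O(A^{-2})$, which does not vanish
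when $A$ is large. At $t=v/A$ we get
$\tr\sigma h_m=v/(v+\Delta)+O(1/A)+o(1)$. Now let $A\to\infty$.

For (iii), take $L=n\Im z$, which we may assume is large, and
$\kappa=\kappa(z)$. For a large fixed $A$, \eqref{eq:block} gives
$\|h_{m_1}\|\le1-c$. From then on Proposition~\ref{prop:stable}(ii) contracts
the norm by a factor $1-c/m$ per step, up to $O(m^{-1.3})$. The exceptional
events have probability $O(L^{-c}+e^{-m^c})=O(m^{-c})$.
\end{proof}

\section{Convergence to the Gaussian free field}\label{sec:gff}

For $m<n$ put $X_m(a)=-2\sum_i\Im\gamma_i$, where the $\gamma_i$ are taken
from $B_m$. These are bounded martingale differences. By \eqref{eq:iso},
\begin{equation}\label{eq:qv}
\E_m[X_m(a)X_m(b)]=\frac1m\Re\tr\sigma\bigl(h_m^{ab}-k_m^{ab}\bigr),\qquad
\E_mX_m(a)^4\lesssim\frac{\|I_m^{(2)}\|}m .
\end{equation}
If $a,b$ have size at most $L$, then Proposition~\ref{prop:two}(i) gives
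\begin{equation}\label{eq:Xdiff}
\E|X_m(a)-X_m(b)|^2\lesssim\sum_i\E|\gamma_i^a-\gamma_i^b|^2
\lesssim\min(1/m,L/m^2).
\end{equation}

\begin{prop}\label{prop:mart}
For points $a,b$ with $\Im z_a,\Im z_b>0$, the quantity
\[
\E\Bigl|Y(a)-Y(b)-\sum_{m<n}\bigl(X_m(a)-X_m(b)\bigr)\Bigr|
\]
is bounded. It tends to zero if $n\Im z_a$ and $n\Im z_b$ tend to infinity.
\end{prop}

\begin{proof}
We use Lemma~\ref{lem:algebra}(iii). For both points
$B_n=\zeta_0(\JJ-1)+o(1)$, and $\zeta_0$ is not real. So $Y_n(a)-Y_n(b)\to0$.
The levels $m\le k$ contribute $O(k)$. Under the additional hypothesis they
contribute $o(1)$, by Lemma~\ref{lem:local}.

Let $r$ be a smooth compactly supported function equal to
$\Im(\log(1-\gamma)+\gamma)$ for $|\gamma|\le2/3$. For $k<m<n$, \eqref{eq:det}
gives
\[
Y_m=X_m+2\sum_ir(\gamma_i)
-\frac12\Im\sum_{\ell'\ne\bar\ell}B_{\ell\ell'}B_{\bar\ell\bar\ell'}
+O\bigl(u\tau+u^2+1\{\text{irregular}\}\bigr).
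\]
The error terms have total mean $o_k(1)$, by \eqref{eq:small} and
Proposition~\ref{prop:stable}. The bilinear term has conditional mean
$O(|\mu|^2)$ and size $O(u)$. Since $\E|\mu|^2+\E u^2\lesssim m^{-1.2}$, its
sum is also $o_k(1)$ in $L^1$.

It remains to treat $r(\gamma)=-\frac12\Im\gamma^2+O(|\gamma|^3)$. Its
conditional mean is $O((\|k_m^{aa}\|+\|I_m^{(2)}\|^{1/2})/m)$ and its
conditional variance is $O(\|I_m^{(2)}\|/m)$. So its sum over $k<m\le\eps n$
is $O(\eps^c+k^{-c})$ in $L^1$. For $m>\eps n$ we compare the two points,
using $|r(\gamma)-r(\gamma')|\lesssim(|\gamma|+|\gamma'|)|\gamma-\gamma'|$. By
\eqref{eq:Xdiff} the differences have total mean
$O(\sqrt{L_n/(\eps n)})=o(1)$. Keeping $k$ and $\eps$ fixed proves the first
claim. Letting $k\to\infty$ and $\eps\to0$ proves the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gff}]
We apply the construction above with $n-\lceil CM\rceil$ old vertices and with
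$L_n$ a large multiple of $M$, so that all graphs in the statement are
covered. The number of old vertices is asymptotic to $n$, and we do not
distinguish the two in estimates.

\step{1}{Moving off the real axis}
Identify $(w,t)$, where $w=x+iy\in\HH$, with the point
$a=(E+wM/n,\,n+\lfloor tM\rfloor)$. The function $Y(a)$ is harmonic in $w$,
and its boundary values are $\sqrt{2\pi}\,\mathcal H$. Take a smooth compactly
supported $\chi$ equal to one near zero, and put
$\psi=-(\partial_x^2+\partial_y^2)(y\chi(y)f(x,t))$. For a function $F$ that
is harmonic and locally bounded up to the boundary, Green's identity gives
\begin{equation}\label{eq:greenid}
\int f(x,t)F(x+i0)\,dx=\int_\HH\psi(w,t)F(w)\,dx\,dy .
\end{equation}
So the variable in the theorem is $(2\pi)^{-1/2}\int\psi(a)Y(a)\,da$. The
kernel $\psi$ is bounded, has bounded support, and has total integral zero. By
Proposition~\ref{prop:mart} and dominated convergence, we may replace
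$\int\psi Y$ by
\[
\sum_{m<n}X_m(\psi),\qquad X_m(\psi)=\int\psi(a)X_m(a)\,da .
\]

\step{2}{Only levels comparable to $M$ matter}
By \eqref{eq:Xdiff} and $\int\psi=0$, the levels $m>AM$ have total variance
$O(1/A)$. By \eqref{eq:qv}, the levels $m<M/A$ have total variance at most a
multiple of
\[
\int|\psi(a)|\sum_{m<M/A}\frac{\E\|h_m^{aa}\|}m\,da .
\]
By Proposition~\ref{prop:two}(iii) the inner sum is $O(\log(2+1/y))$. For
fixed $y$, its upper limit as $n\to\infty$ is $O((Ay)^{-c})$, where we use
Lemma~\ref{lem:local} for bounded $m$. So this variance also vanishes as
$n\to\infty$ and then $A\to\infty$.

\step{3}{The initial defect}
Let $a=(w,t)$ and $b=(w',t')$ with $t\ge t'$. Since $\Gamma_n$ has zero
diagonal,
\[
2d\Delta^{ab}=\sum_e\Bigl(1-\sum_f(\Gamma^a_n)_{ef}
\overline{(\Gamma^b_n)_{ef}}\Bigr).
\]
An isolated vertex contributes $2d(1-q\zeta_a\bar\zeta_b)$, and
\[
1-q\zeta_a\bar\zeta_b=-\frac{iM}{ns}(w-\bar w')+o(M/n).
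\]
Call a new vertex simple if it is inserted after $d$ distinct old vertices and
is the only new vertex in its component of the auxiliary graph. The expected
number of other new vertices is $O(M^2/n)$, so we may assume that there are
$o(M)$ of them. Their components contribute $o(M)$.

The component of a simple vertex contributes $o(1)$ if the vertex belongs to
both graphs or to neither. Suppose it belongs to that of $a$ only. At each of
its $d$ old neighbors, one half-edge has moved by one step. This changes $2q$
entries from $\zeta$ to $\zeta^2$, and the other entries in the support of
$\Gamma^b_n$ are unchanged. The contribution is $2d(1-\zeta_0)+o(1)$. Hence
\[
\frac{\Delta^{ab}}M\to\Delta(a,b):=-\frac is(w-\bar w')+(t-t')(1-\zeta_0).
\]
This has positive real part. For $t<t'$ the limit is $\overline{\Delta(b,a)}$.

\step{4}{The central limit theorem}
By \eqref{eq:qv}, Proposition~\ref{prop:stable}(iii) and
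Proposition~\ref{prop:two}(ii),
\[
\sum_{M/A\le m\le AM}\E_mX_m(\psi)^2\to
\iint\psi(a)\psi(b)\,\Re\int_{1/A}^A\frac{dv}{v+\Delta(a,b)}\,da\,db
\]
in probability, and the sum of the fourth moments tends to zero. So the
martingale central limit theorem applies. As $A\to\infty$, the variance tends
to $-\iint\psi(a)\psi(b)\log|\Delta(a,b)|$, since $\int\psi=0$. For $t\ne t'$
the kernel $\log|\Delta|$ is harmonic in $w$ and in $w'$, with boundary value
$\log|\xi(x,t)-\xi(x',t')|$. Two applications of \eqref{eq:greenid} complete
the proof.
\end{proof}

\section{Process limit for local eigenvalue statistics}

In this section the scattering matrices are those of $G_n$ itself, so $n'=n$.
We put $\kappa=\kappa(E)$ and write $\Gamma_m(w)$ for the matrix at $z=E+w/n$,
expressed in the Helmert basis. The circular orthogonal ensemble COE$(N)$ is
the law of $UU^T$ for a Haar unitary $N\times N$ matrix $U$. We use three
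classical facts about it \cite{For}. Its eigenvectors form a Haar orthogonal
matrix independent of the eigenvalues. Its eigenangles, scaled to unit
intensity, converge to $\Sine$. The number of scaled angles in an interval of
length $L$ has variance $O(\log(2+L))$.

\subsection{Dependence on the energy}

\begin{lemma}\label{lem:curve}
Fix $r>0$. On an event of probability $1-o_k(1)$, the matrix $H_k$ is
invertible for all complex $|w|\le r$, and
\[
\sup_{|w|\le r}\|\Gamma_k(w)-\Gamma_k(0)\|_2\lesssim k^{-0.1}.
\]
Moreover $\tr D_k^{w0}=-2d\,iw/s+o_k(1)$ in $L^2$ of the circle $|w|=r$.
\end{lemma}

\begin{proof}
At level $n-1$ the matrix $H_{n-1}$ is invertible, and
$\Gamma_{n-1}=\zeta(\JJ-1)\otimes1$. Thus $K_m=\partial_w\Gamma_m$ starts with
$\|K_{n-1}\|_1\lesssim1$ and $\|K_{n-1}\|_2^2\lesssim1/n$.

Run the process down to a large level $k$. Stop it if a step is irregular at
$w=0$, if $V_m>m^{-0.6}$ at $w=0$, or if
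$\oint_{|w|=r}\|K_m\|_2^2\,|dw|>m^{-0.2}$. Before stopping, integration along
the circle and the maximum principle give
$\|\Gamma_m(w)-\Gamma_m(0)\|_2\lesssim m^{-0.1}$ on the disc. So $Q(w)$ is
bounded whenever the step is regular at zero, and $H_{m-1}$ stays invertible
on the disc. Also $V_m(w)\lesssim m^{-0.6}$, and $D^{ww}_m$ and $D^{w0}_m$ have
bounded Hilbert--Schmidt norm because $D_m^{00}=0$. These are the only
properties used in Lemma~\ref{lem:step}. Hence its part (ii) applies to
$R_wR_w^*-1$ and to $R_wR_0^*-1$.

Write $F=R_wR_w^*-1$. Since $K_{m-1}=R_w^TK_mR_w$ and $K_m$ is symmetric,
\begin{align*}
\|K_{m-1}\|_1&\le\|K_m\|_1+\tr|K_m|F,\\
\|K_{m-1}\|_2^2&\le\|K_m\|_2^2+2\tr|K_m|^2F
+\bigl\||K_m|^{1/2}F|K_m|^{1/2}\bigr\|_2^2 .
\end{align*}
For the stopped process, the first line gives $\E\|K_m\|_1^2\lesssim1$. The
second shows that the drift of $\|K_m\|_2^2$ is at most
$Cm^{-1.3}\|K_m\|_1^2$. So $\E\|K_m\|_2^2\lesssim m^{-0.3}$. By the maximal
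inequality on dyadic blocks of levels, the third stopping rule is invoked with
probability $O(k^{-0.1})$. The first two are invoked with probability $o_k(1)$
by Proposition~\ref{prop:stable}.

Finally, $\E\|D_m^{w0}\|_1^2\lesssim\E\oint\|K_m\|_1^2\,|dw|\lesssim1$. By
Lemma~\ref{lem:step}(ii), the stopped value of $\tr D_k^{w0}$ is within
$O(k^{-0.3})$ in $L^2$ of its initial value
$2d(n-1)(1-q\zeta\bar\zeta_0)$, which tends to $-2d\,iw/s$.
\end{proof}

\subsection{Unitary invariance}

Fix $K$. Let $\mathcal G_K(w)$ be the compression of $T^T(z-A_n)^{-1}T$ to the
vectors $\alpha_{\ell,j}$ with $1\le j\le K$. Let $\mathcal G_K'(w)$ be its
compression to the half-edges $e_{\ell,j}$ with $1\le j\le K$. Put
$W=1+(E/2d)\sigma$, which is positive definite.

\begin{lemma}\label{lem:gauss}
The holomorphic functions $\mathcal G_K$ and $\mathcal G_K'$ on $\HH$ are
tight. They have the same subsequential limits in law, jointly with
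$\Xi_0^{(n)}$. In any such limit, the law of the function
$W^{-1/2}(\mathcal G_K-G_{\rm tree})W^{-1/2}$ is invariant under conjugation by
$O(2dK)$.
\end{lemma}

\begin{proof}
Let $x_l=n(\lambda_l-E)$, where $\lambda_l$ are the eigenvalues of $A_n$. We
first show that
\begin{equation}\label{eq:count}
\E\,\#\{l:|x_l|\le L\}\lesssim L\qquad(L\ge1).
\end{equation}
By the Kesten--McKay law this holds for $L\ge L_n/2$, if $L_n/n\to0$ slowly
enough. For smaller $L$, compare $Y$ at $w=-L+iL$ and at $w=L+iL$. The
difference is at least $c\,\#\{l:|x_l|\le L\}-CL$. Its absolute mean is
$O(L)$ by Proposition~\ref{prop:mart} and \eqref{eq:Xdiff}. This proves
\eqref{eq:count}.

By Lemma~\ref{lem:local} and \eqref{eq:green},
$\mathcal G_K(ik)=G_{\rm tree}+o_k(1)$. By \eqref{eq:count}, an entry of the
resolvent at $w=ik$ between two independent uniform vertices has mean square
$O(1/k)$. The case $K=1$ therefore says that the average of the $2\times2$
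resolvent blocks at two random links of one color is close to its tree value.
Applying this to the three pairs among three links shows that each block is.
So $\mathcal G'_K(ik)=G_{\rm tree}+o_k(1)$ too.

Let $v_l$ be real orthogonal eigenvectors with $|v_l|^2=n$. The resolvents at
$w$ and at $ik$ differ by
\[
\sum_l\Bigl(\frac1{w-x_l}-\frac1{ik-x_l}\Bigr)v_lv_l^T .
\]
By \eqref{eq:count}, this gives tightness. It also shows that the terms with
$|x_l|>L$ contribute $O(k/L)$ in mean to either compression, locally uniformly
in $w$. The number of remaining terms is tight.

Apply Theorem~\ref{thm:wave} of the Appendix to the remaining eigenvectors.
Given the graph, their values at the ends of the sampled links are
asymptotically independent across links. They are centered Gaussian with
covariance $W\otimes C$, for a matrix $C$ that depends on the graph only.
Orthonormal combinations of the links of one color have the same law. After
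multiplication by $W^{-1/2}$ we obtain $2dK$ independent $N(0,C)$ vectors,
whose joint law is $O(2dK)$-invariant. Let $L\to\infty$ and then
$k\to\infty$.
\end{proof}

Pass to a subsequence along which the bounded holomorphic functions $\Gamma_K$
on $\HH$ converge jointly in law for all $K$. We use the same letters for the
limits. The conclusions of Lemma~\ref{lem:curve} pass to them. Define
\[
S_K=\sqrt{1+\kappa^2}\,\Gamma_K(1+i\kappa\Gamma_K)^{-1},\qquad
\Sigma=\frac{\sigma+i\kappa}{\sqrt{1+\kappa^2}},\qquad
\hat S_K=\Sigma^{1/2}S_K\Sigma^{1/2}.
\]
The matrix $\Sigma$ is symmetric and unitary. With
$s_0=i\kappa/\sqrt{1+\kappa^2}$ we have
\begin{equation}\label{eq:mobius}
\frac{\Gamma_K+i\kappa}{\sqrt{1+\kappa^2}}=(S_K+s_0)(1+\bar s_0S_K)^{-1},\qquad
1-\sigma\Gamma_K=(1-\Sigma S_K)(1+i\kappa\Gamma_K).
\end{equation}
So $S_K$ is a symmetric contraction, and it is unitary at $w=0$ on the event
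of Lemma~\ref{lem:curve}. From
$i\kappa\pm1=(1\pm\zeta_0)(1\mp\bar\zeta_0)/(\zeta_0-\bar\zeta_0)$ we get
\[
\frac{(1+\zeta_0\sigma)^2}{(1-\zeta_0^2)(\sigma+i\kappa)}
=2i\Im G_{\rm tree}=-2\pi i\rho(E)W .
\]
For a suitable choice of $\Sigma^{1/2}$ as a function of $\sigma$,
\eqref{eq:green} therefore becomes
\begin{equation}\label{eq:cayley}
W^{-1/2}(\mathcal G_K-G_{\rm tree})W^{-1/2}
=-2\pi i\rho(E)\,\hat S_K(1-\hat S_K)^{-1}.
\end{equation}
The inverse exists on $\HH$ because $\mathcal G_K$ is tight.

\begin{prop}\label{prop:coe}
Let $N=2dK$. For every $U\in SU(N)$, the functions $U\hat S_KU^T$ and
$\hat S_K$ have the same law. The boundary value $\hat S_K(0)$ exists almost
surely and has law \textup{COE}$(N)$.
\end{prop}

\begin{proof}
The unitary matrices $U$ that preserve the law form a closed group. It
contains $O(N)$, by Lemma~\ref{lem:gauss} and \eqref{eq:cayley}. Now exchange
$e_{\ell,0}$ and $e_{\ell,1}$ for one label $\ell$. This rewires two links,
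preserves the law of the construction, and does not change $H_K$. It
conjugates $\Gamma_K$ by the matrix $P$ that changes the sign of
$\alpha_{\ell,1}$. So the group contains $U_0=\Sigma^{1/2}P\Sigma^{-1/2}$.

The algebra $\mathfrak u(N)$ is the sum of $\mathfrak{so}(N)$, the center, and
the traceless imaginary symmetric matrices. The last summand is irreducible
under $SO(N)$. Hence the Lie algebra of our group either contains
$\mathfrak{su}(N)$ or has derived algebra $\mathfrak{so}(N)$. In the second
case $U_0$ normalizes $SO(N)$, so $U_0U_0^T$ is scalar. Then
$P\sigma P+i\kappa$ is a multiple of $\sigma+i\kappa$. This is false, since
$\kappa\ne0$ and $P\sigma P\ne\sigma$. So the group contains $SU(N)$.

For $k>K$, the event that $\hat S_k$ has a unitary boundary value at zero is
invariant under this action, and its probability tends to one as $k\to\infty$.
On that event, given its determinant, $S=\hat S_k(0)$ is a COE matrix
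conditioned on that determinant. It remains to randomize the determinant.

By \eqref{eq:cayley}, $(1-\hat S_K)^{-1}$ is a corner of $(1-\hat S_k)^{-1}$.
So we reach $1-\hat S_K(0)$ from $1-S$ by taking Schur complements, one
coordinate at a time. If one such step takes a $j\times j$ matrix $S$ to $S'$,
then $S'$ is symmetric and unitary, and
\[
\det(-S')=\det(-S)\,e^{-2i\arg(1-S_{jj})} .
\]
Given $\det S$, the entry $S_{jj}$ has the law of $v^Tv$ for a uniform unit
vector $v\in\CC^j$. In particular $S_{jj}\ne1$ almost surely. Given also
$S_{jj}$, the law of $S'$ is $SU(j-1)$-invariant. The successive phases are
therefore independent of each other and of $\det\hat S_k(0)$.

The law of $S_{jj}$ is rotation invariant, with $\E|S_{jj}|^2=2/(j+1)$ and
$\E|S_{jj}|^3\lesssim j^{-3/2}$. So the $l$th Fourier coefficient of the $j$th
phase is $1-2l^2/j+O_l(j^{-3/2})$. For $l\ne0$ the product over $N<j\le2dk$
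tends to zero as $k\to\infty$. Thus $\det\hat S_K(0)$ is uniform, and
$\hat S_K(0)$ is COE$(N)$.
\end{proof}

\subsection{Identification of the limit}

\begin{proof}[Proof of Theorem~\ref{thm:bead}]
It suffices to treat $0\le j\le J$ for fixed $J$, and to identify the limit
along a subsequence as above.

\step{1}{Inserting vertices}
With probability $1-o(1)$, the $J$ new vertices are inserted into distinct
links, which we may take to be the links $1,\dots,J$. Let $U_j$ have columns
$Te_{\ell,l}$ for $1\le l\le j$. Let $\one_j$ be the $2dj\times j$ matrix that
sums over the labels. Then
\[
A_{n+j}=\begin{pmatrix}A_n-U_j\sigma U_j^T&U_j\one_j\\
\one_j^TU_j^T&0\end{pmatrix}.
\]
Define $\tilde A_{n+j}$ by the same formula, with $\alpha_{\ell,l}$ in place
of $e_{\ell,l}$. The ratio $\det(z-A_{n+j})/\det(z-A_n)$ is a fixed polynomial
in $z$ and the entries of $\mathcal G_J'$. For $\tilde A_{n+j}$ it is the same
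polynomial in $z$ and $\mathcal G_J$.

Let $\sigma_j$ be obtained from $\sigma$ by replacing its first $j$ blocks by
$\zeta(\JJ-1)$. Eliminating the new vertices and using
$z-2d\zeta=(1-\zeta^2)/\zeta$ gives, for $k\ge J$,
\begin{equation}\label{eq:secular}
\det(z-\tilde A_{n+j})=\zeta^{-j}(1-\zeta^2)^{-dk-(d-1)j}
\det H_k\,\det(1-\sigma_j\Gamma_k).
\end{equation}
By Lemma~\ref{lem:local}, the limit of each ratio tends in probability to a
nonzero constant as $w\to i\infty$. So it does not vanish identically. Its
logarithmic derivative is the Stieltjes transform of the difference of the two
limiting spectra, whose counting functions differ by $O(j)$. By
Lemma~\ref{lem:gauss}, the rescaled spectra of $(A_{n+j})_{j\le J}$ and
$(\tilde A_{n+j})_{j\le J}$ thus have the same joint limit.

By \eqref{eq:secular}, \eqref{eq:mobius}, Lemma~\ref{lem:curve} and Hurwitz's
theorem, the following holds with probability $1-o_k(1)$. In the variable $w$,
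the $j$th limiting spectrum in $|w|<r$ is the zero set of
\[
\det\bigl(1-\Lambda_j\hat S_k(w)\bigr),\qquad
\Lambda_j=(\sigma_j+i\kappa)(\sigma+i\kappa)^{-1},
\]
where now $\zeta=\zeta_0$. The matrices $\sigma$ and $\JJ$ commute, so all
$\Lambda_j$ are diagonal in one real orthonormal basis. In each modified
block, their eigenvalues are
\[
\frac{i\kappa-\zeta_0}{i\kappa-1}=\frac{1+\zeta_0}{1+\bar\zeta_0},\qquad
\frac{i\kappa-\zeta_0}{i\kappa+1}=\frac{1-\zeta_0}{1-\bar\zeta_0},\qquad
\frac{i\kappa+q\zeta_0}{i\kappa+1}=\frac{1+q\zeta_0}{1+q\bar\zeta_0},
\]
with multiplicities $d$, $d-1$ and $1$. Writing these as $e^{i\chi}$, the
values of $\cot(\chi/2)$ are
\begin{equation}\label{eq:angles}
-\frac{2q+E}s,\qquad\frac{2q-E}s,\qquad-\frac{2+E}s .
\end{equation}

\step{2}{Replacing zeros by eigenangles}
Put $N=2dk$ and let $k\to\infty$. Write $\hat S_k(w)=V(1+\Theta(w))V^T$, where
$V$ is a unitary function of $\hat S_k(0)$ and $\Theta(0)=0$. By
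Proposition~\ref{prop:coe}, given $V$, the law of the symmetric matrix
function $\Theta$ is invariant under conjugation by $SO(N)$. By
Lemma~\ref{lem:curve}, $\|\Theta\|_2\lesssim k^{-0.1}$ on the disc, with
probability tending to one. Conditional on $V$ and on the conjugacy class of
$\Theta$, the matrix $\Theta^\circ=\Theta-N^{-1}\tr\Theta$ satisfies
\begin{equation}\label{eq:haar}
\E|\tr F\Theta^\circ|^2\lesssim N^{-2}\|F\|_2^2\|\Theta\|_2^2
\end{equation}
for every fixed matrix $F$, by Schur orthogonality.

Expanding the first identity in \eqref{eq:mobius} gives
\[
-\frac{\tr D_k^{w0}}{1+\kappa^2}=\tr F\Theta+O(\|\Theta\|_2^2),
\]
where $F$ depends only on $V$ and is unitarily conjugate to the Poisson kernel
$(1-|s_0|^2)\,|1+\bar s_0S_k(0)|^{-2}$. Since $S_k(0)$ is COE,
$N^{-1}\tr F\to1$ in probability. By \eqref{eq:haar} and
Lemma~\ref{lem:curve},
\[
\tr\Theta(w)\to\frac{2d\,iw}{s(1+\kappa^2)}=2\pi i\rho(E)w
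\]
in probability, locally uniformly in the disc.

The matrix $V^T\Lambda_jV$ is symmetric and unitary, so it has a real
orthonormal eigenbasis. Its eigenvalues $e^{i\phi_l}$, with $|\phi_l|\le\pi$,
are those of the COE matrix $\Lambda_j^{1/2}\hat S_k(0)\Lambda_j^{1/2}$. In
this basis, the function of Step 1 is a nonzero constant times
$\det(1-P^{1/2}\Theta P^{1/2})$, where
$P=\operatorname{diag}(1/(e^{-i\phi_l}-1))$. The angles have uniform
intensity. Hence $\|P\|_2/N$ and $\|P\|_1/(N\log N)$ are tight. By
\eqref{eq:haar}, applied to each entry, the conditional mean of
$\|P^{1/2}\Theta^\circ P^{1/2}\|_2^2$ is
$O(N^{-2}\|P\|_1^2\|\Theta\|_2^2)$, which tends to zero in probability. Thus
\[
\bigl\|P^{1/2}\Theta(w)P^{1/2}-2\pi i\rho(E)wP/N\bigr\|_2\to0
\]
in probability, locally uniformly in the disc.

The regularized determinant $\det(1-X)e^{\tr X}$ is uniformly continuous on
Hilbert--Schmidt balls, uniformly in the dimension \cite[Chapter 9]{Sim}.
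Along both of the matrix functions above it equals one at $w=0$. By Hurwitz's
theorem, the zeros in the variable $y=\rho(E)w$ approach the configuration
$\{-N\phi_l/2\pi\}$ in probability. This holds jointly for $j\le J$. It
remains to find the joint limit of the eigenangles of the matrices
$\Lambda_jS$, where $S$ is COE$(N)$.

\step{3}{Rank one changes of the COE}
Introduce the $2dJ$ nontrivial eigenvalues of $\Lambda_J$ one at a time.
Suppose that $\Lambda$ contains the first $p$ of them, on the coordinates
$1,\dots,p$, and that the next is $e^{i\chi}$. The matrix
$S'=\Lambda^{1/2}S\Lambda^{1/2}$ is COE. Let $y_l=-N\phi_l/2\pi$ be its scaled
eigenangles. By orthogonal invariance, we may replace the next coordinate
vector by an independent uniform unit vector $v$ orthogonal to the first $p$.
This does not change the joint law of the first $p+2$ spectra. By the
determinant formula for a rank one perturbation, the new scaled angles are the
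solutions of
\[
v^T\mathcal C(y)v=\cot(\chi/2).
\]
Here $\mathcal C(y)$ has the eigenvectors of $S'$ and the eigenvalues
$\cot(\pi(y_l-y)/N)$.

Realize $v$ by projecting and normalizing a standard Gaussian vector $g$. For
nonreal $y$ and each fixed coordinate vector $e$, the variable
$|\mathcal C(y)e|^2/N$ is tight. So the projection changes the left side by
$o(1)$, and that side equals
\[
\frac1N\sum_lg_l^2\cot\frac{\pi(y_l-y)}N+o(1).
\]
The $g_l$ are the coordinates of $g$ in the eigenbasis of $S'$. They are
standard Gaussian variables independent of all earlier spectra.

The terms with $|y_l|>L$ tend to zero in $L^2$ as $L\to\infty$, uniformly in
$N$ and locally uniformly in $y$. For the part weighted by $g_l^2-1$ this
follows from independence. For the rest it follows from the oddness of the
cotangent, summation by parts, and the logarithmic variance bound. Hence the
left side converges, jointly with the earlier spectra, to $1/\pi$ times the
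series in \eqref{eq:bead}. These functions map $\HH$ to itself and are
meromorphic with converging poles, so their real level sets converge too. By
induction on $p$, the successive spectra converge to the Markov chain started
from $\Sine$ with kernels $\Kk_{\cot(\chi/2)}$. Observing every $(2d)$th step
and using \eqref{eq:angles} proves the theorem, since $r$ was arbitrary.
\end{proof}

\appendix
\section*{Appendix: Almost eigenvectors in the permutation model}

The following result is a version, for labeled edges, of the theorem of
Backhausz and Szegedy \cite{BS}. We do not need to identify the matrix $C$.

\begin{thm}\label{thm:wave}
Fix $r$. Let $v\colon[n]\to\RR^r$ depend on $G_n$, with $|v|^2=O(n)$ and
$|(A_n-E)v|^2=o(n)$. Then there are random positive semidefinite $r\times r$
matrices $C$ of bounded norm with the following property. For each $i$, the
Prokhorov distance between the empirical law of $(v(x),v(\pi_i(x)))$ and
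\[
N\Bigl(0,\begin{pmatrix}1&E/2d\\E/2d&1\end{pmatrix}\otimes C\Bigr)
\]
tends to zero in probability.
\end{thm}

\begin{proof}
The \emph{star law} of a function $v$ on $[n]$ is the empirical law of
$(X_0,(X_\ell)_\ell)=(v(x),(v(\ell x))_\ell)$. We write $\mathsf H$ for
Shannon entropy and $\mathsf h$ for differential entropy.

\step{1}{Counting}
Consider functions with values in a fixed finite set and with a given star
law. There are at most $e^{n\mathsf H(X)}$ ways to assign star patterns to the
vertices. The permutation $\pi_i$ is compatible with such an assignment with
probability $\exp(-n\mathsf H(X_0,X_{\pi_i})+O(\log n))$. There are
polynomially many star laws. By Markov's inequality and the Borel--Cantelli
lemma, almost surely, for every finite set and all large $n$, each star law is
realized by at most
\begin{equation}\label{eq:first}
\exp\Bigl(n\Bigl[\mathsf H(X)-\sum_i\mathsf H(X_0,X_{\pi_i})\Bigr]
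+\sqrt n\Bigr)
\end{equation}
functions. Passing to subsequences, we may work with deterministic graphs that
satisfy this bound and converge locally to the tree. We may also assume that
the star law of $v$ converges to a law $\nu$. This law has finite second
moments and is supported on $\{\sum_\ell X_\ell=EX_0\}$. Under it,
$(X_0,X_\ell)$ and $(X_{\bar\ell},X_0)$ have the same law. In particular it is
centered, since $E\ne2d$.

\step{2}{A lower bound on the entropy}
Let $\nu_0$ be the star law of $r$ independent Gaussian waves of energy $E$.
It is the centered Gaussian law on the same subspace, symmetric in the labels,
for which every $X_\ell$ and $X_0$ are standard and $\E X_0X_\ell^T=E/2d$. Fix
one label $\ell_0$, and for laws on this subspace define
\[
\mathcal B=\mathsf h\bigl(X_0,(X_\ell)_{\ell\ne\ell_0}\bigr)
-\sum_i\mathsf h(X_0,X_{\pi_i}).
\]
The two terms involve the same dimension $2dr$, so $\mathcal B$ is scale
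invariant. Under $\nu_0$, given $X_0$, the $X_\ell$ have variance
$1-E^2/4d^2$ and correlation $-1/q$. Computing determinants, and using
\eqref{eq:logpot} with $|1-\zeta_0^2|^2=(4d^2-E^2)/q^2$, we obtain
\begin{equation}\label{eq:value}
\mathcal B(\nu_0)=\frac r2\log\frac{(4d^2-E^2)^{d-1}}{q^q}
=-r\int\log|x-E|\rho(x)\,dx .
\end{equation}

Fix $\eta>0$ and put $\eps^{-2}=\int((x-E)^2+\eta^2)^{-1}\rho(x)\,dx$. Add to
each coordinate of $v$ an independent centered Gaussian vector with covariance
$\eps^2((A_n-E)^2+\eta^2)^{-1}$. Call the result $v'$. By local convergence
and the Gaussian Poincar\'e inequality, its star law converges in probability
to $\nu*\nu_\eta$, where $\nu_\eta$ is a nondegenerate Gaussian law. The
spectral measure of the noise tends to a unit mass at $E$ as $\eta\to0$. Hence
$\nu_\eta\to\nu_0$.

Round $v'$ to a grid of mesh $\delta$, and merge all values outside a large
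box into one symbol. By \eqref{eq:first}, the entropy of this finite-valued
function is at most $n$ times the bracket there, evaluated at the limiting
star law, plus $o(n)$. Undoing the merging costs an entropy per vertex that
tends to zero as the box grows. This follows from subadditivity and the bound
on second moments. The rounded function has entropy at least
$\mathsf h(v')-rn\log\delta$. Let the box grow, and then let $\delta\to0$. The
terms in $\log\delta$ cancel, and under $\nu*\nu_\eta$ we obtain
\[
\mathsf h(X)-\sum_i\mathsf h(X_0,X_{\pi_i})\ge\frac r2\log(2\pi e\eps^2)
-\frac r2\int\log\bigl((x-E)^2+\eta^2\bigr)\rho(x)\,dx .
\]
Each coordinate of $\sum_\ell X_\ell-EX_0$ has variance at most $\eps^2$. So
\[
\mathsf h(X)\le\mathsf h\bigl(X_0,(X_\ell)_{\ell\ne\ell_0}\bigr)
+\frac r2\log(2\pi e\eps^2).
\]
The remaining entropies are those of fixed laws with finite second moments,
convolved with Gaussian laws whose covariances have nondegenerate limits. They
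converge as $\eta\to0$. By \eqref{eq:value},
\begin{equation}\label{eq:lower}
\mathcal B(\nu*\nu_0)\ge\mathcal B(\nu_0).
\end{equation}

\step{3}{Heat flow}
Give the subspace the Euclidean structure in which $\nu_0$ is standard. Put
$\cos\omega=E/2d$ with $0<\omega<\pi$, and write
$X_\ell=X_0\cos\omega+Z_\ell\sin\omega$. In each of the $r$ coordinates, $X_0$
and $Z_\ell$ are the components along unit vectors $b_0$ and $b_\ell$. Here
$b_0$ is orthogonal to all $b_\ell$, and the $b_\ell$ are the vertices of a
regular simplex centered at zero. Let $P_\ell$ be the operator on the plane of
$(b_0,b_\ell)$ with matrix
\[
P=\frac1{2d}\begin{pmatrix}1&\beta\\\beta&q\end{pmatrix},\qquad
\beta=\frac{q-1}2\cot\omega .
\]
Then $\sum_\ell P_\ell=1$. The matrix $P$ is positive definite, because
$\beta^2<q$ is equivalent to $E^2<4q$. Also $P+FPF=1$, where
$F=\bigl(\begin{smallmatrix}\cos\omega&\sin\omega\\
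\sin\omega&-\cos\omega\end{smallmatrix}\bigr)$ is the reflection that
exchanges the two ends of an edge.

Run the heat flow from $\nu*\nu_0$, and let $\varphi$ be the gradient of the
logarithm of the density. The corresponding gradient $\varphi_\ell$ for the
marginal $(X_0,Z_\ell)$ is the conditional expectation of the projection of
$\varphi$ to that plane. By Jensen's inequality,
\begin{equation}\label{eq:fisher}
\E|\varphi|^2=\sum_\ell\E\langle\varphi,P_\ell\varphi\rangle
\ge\sum_\ell\E\langle\varphi_\ell,P\varphi_\ell\rangle
=\sum_i\E|\varphi_{\pi_i}|^2 .
\end{equation}
In the last step we paired $\ell$ with $\bar\ell$ and used $P+FPF=1$. By de
Bruijn's identity, $\mathcal B$ is nondecreasing along the flow. By scale
invariance it tends to $\mathcal B(\nu_0)$. In view of \eqref{eq:lower} it is
constant, so \eqref{eq:fisher} is an equality at positive times.

\step{4}{The case of equality}
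At such a time the density is smooth and positive. For every $\ell$, the
derivatives of its logarithm along $b_0$ and $b_\ell$ depend only on
$(X_0,Z_\ell)$. For $\ell\ne\ell'$ the variables $X_0,Z_\ell,Z_{\ell'}$ vary
freely. So the derivative along $b_0$ depends only on $X_0$. Hence $X_0$ is
independent of $(Z_\ell)_\ell$, and the derivative along $b_\ell$ is a
function $g_\ell(Z_\ell)$.

The Jacobian $Dg_\ell$ is a Hessian, and hence symmetric. Since
$\langle b_\ell,b_{\ell'}\rangle\ne0$, equality of mixed derivatives gives
$Dg_\ell(Z_\ell)=Dg_{\ell'}(Z_{\ell'})$. So these Jacobians all equal one
constant matrix $-C_1^{-1}$. Thus $(Z_\ell)_\ell$ is Gaussian, and each
$Z_\ell$ has law $N(0,C_1)$. Since $X_0$ has the same law as
$X_0\cos\omega+Z_\ell\sin\omega$, iteration shows that $X_0$ is $N(0,C_1)$ as
well.

Every edge marginal now has the form in the theorem, with the same matrix
$C_1$. Dividing characteristic functions by that of the added Gaussian gives
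the same form for $\nu$. The resulting matrix $C$ is bounded by Fatou's lemma.
\end{proof}

\end{document}
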